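\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Sl}{Corollary}[section]
\newtheorem{Hyp}{Conjecture}[section]
\theoremstyle{remark}
\newtheorem{Zam}{Remark}[section]
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathfrak D}
\newcommand{\R}{\mathfrak R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\ct}[1]{\langle #1\rangle}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title{A local form of the Bourgain--Kontorovich theorem\\ at the optimal scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider continued fractions with partial quotients in a finite alphabet of
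dimension $\delta>1/\sqrt2$. We prove that their denominators make up a positive
proportion of the integers up to $N$ even after a typical initial block of
partial quotients, with continuant as large as $N^{1-1/(2\delta)}$, has been
prescribed. This exponent is best possible, since only $O(N)$ fractions then
remain. Positive proportion was previously published for $\delta>0.7748\ldots$,
with nothing prescribed. The proof rests on a sharp $L^p$ estimate for
trigonometric sums over continued fractions.

\medskip\noindent\textbf{Bibliography:} 18 titles.

\noindent\textbf{Keywords:} continued fraction, continuant, trigonometric sum,
Zaremba's conjecture, two-ends Furstenberg inequality.
\end{abstract}

\section{History of the problem}

Let $\A\subset\mathbb N$ be a finite alphabet with at least two letters, and let
$A=\max\A$. For a word $w=(a_1,\dots,a_k)$ in this alphabet put
\[
[w]=\cfrac1{a_1+\cfrac1{\ddots+\cfrac1{a_k}}}.
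\]
The continuant $\ct w$ is the denominator of $[w]$ in lowest terms; the empty
word has $[w]=0$ and $\ct w=1$. Let $\R$ be the set of all fractions $[w]$, and
$\D(N)$ the set of continuants not exceeding $N$. Let $\delta$ be the Hausdorff
dimension of the set of infinite continued fractions with partial quotients in
$\A$.

Zaremba \cite{Za} conjectured that every positive integer is a continuant when
$\A=\{1,\dots,5\}$. For a general alphabet there is Hensley's estimate
(\cite{He1}, see also \cite{BK})
\begin{equation}\label{count}
|\{w:\ct w\le N\}|\asymp N^{2\delta}\qquad(N\ge1).
\end{equation}
It suggests the following weak form of a conjecture from \cite{He2}.

\begin{Hyp}\label{hyp}
If $\delta>1/2$, then
\begin{equation}\label{pp}
|\D(N)|\gg N.
\end{equation}
\end{Hyp}

Bourgain and Kontorovich \cite{BK} proved \eqref{pp} for $\delta>307/312$.
Frolenkov and Kan \cite{FK} reached $\delta>5/6$, and Huang \cite{Hu} obtained a
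density one theorem in the same range. Our starting point is the next step.

\begin{Th}[Kan {\cite[Theorem 2.1]{K3}}]\label{kan}
If $\delta>4/5$, then \eqref{pp} holds.
\end{Th}

Kan later lowered the threshold to $0.7807\ldots$ \cite{K5} and to
$0.7748\ldots$ \cite{K21}. For smaller $\delta$ he proved weaker lower bounds,
such as $|\D(N)|\gg N^{0.555}$ for $\A=\{1,2\}$ \cite{K22}. Recently Zhang
\cite{Zh}, building on work of Shkredov \cite{Sh}, showed that all integers
occur for $\A=\{1,\dots,A\}$ with $A$ sufficiently large.

Conjecture \ref{hyp} expresses the principle that a natural family of continued
fractions should have as many different denominators as counting permits. The
theorems on \eqref{pp} quoted above concern families of more than $N^{3/2}$
fractions. We establish the principle for families of every size, including the
critical size $N$.

\section{Main results}

Let $U(M)$ be the set of words with continuant at least $M$ all of whose proper
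prefixes have continuant less than $M$. Every word with $\ct w\ge M$ has exactly
one prefix in $U(M)$, and \eqref{count} gives $|U(M)|\asymp M^{2\delta}$. Put
\[
\D_u(N)=\{\ct{uv}:\ v\text{ a word},\ \ct{uv}\le N\}.
\]
Prescribing $u\in U(M)$ confines the fraction to an interval of length
$O(M^{-2})$. By \eqref{count} we always have
$|\D_u(N)|\ll\min\{N,(N/M)^{2\delta}\}$. The main result is that this trivial
bound is attained.

\begin{Th}\label{main}
Let $\delta>1/\sqrt2=0.7071\ldots$. There is $c=c(\A)>0$ such that, whenever
$1\le M\le N/(2A+2)$ and $0<\eta<1$, all but at most $\eta|U(M)|$ of the words
$u\in U(M)$ satisfy
\begin{equation}\label{loc}
|\D_u(N)|\ge c\eta\min\{N,(N/M)^{2\delta}\}.
\end{equation}
\end{Th}

\begin{Zam}
The case $M=1$ is \eqref{pp}, so it contains Theorem \ref{kan} and the later
reductions of its threshold. By \eqref{loc}, positive proportion persists up to
$M\asymp N^{1-1/(2\delta)}$, with no loss in the exponent. It fails for every
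$u$ when $M$ is of larger order. For example, the alphabet $\{1,2,3,4,10\}$ of
\cite{K3} has $\delta>4/5$, and one may take $M=N^{3/8}$.
\end{Zam}

We deduce Theorem \ref{main} from the exact order of the number of close pairs
with a common denominator.

\begin{Th}\label{pairs}
Let $\delta>1/\sqrt2$ and $0<\tau\le1$. Let $\Pi(N,\tau)$ be the number of pairs
of reduced fractions $b/d,\,b'/d\in\R$ with $d\le N$ and $|b/d-b'/d|\le\tau$.
Then
\begin{equation}\label{pair}
\Pi(N,\tau)\asymp N^{2\delta}+\tau^{\delta}N^{4\delta-1}.
\end{equation}
\end{Th}

For the remaining alphabets the method gives the following.

\begin{Th}\label{small}
If $1/2<\delta\le1/\sqrt2$, then
$|\D(N)|\gg_\ep N^{\delta(1+2\delta)/(1+\delta)-\ep}$ for every $\ep>0$.
\end{Th}

\begin{Zam}
The alphabets $\{1,2\}$ and $\{1,2,4\}$ have $\delta=0.53128\ldots$ and
$\delta=0.6692\ldots$ \cite{J}. For them we get $|\D(N)|\gg N^{0.715}$ and
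$|\D(N)|\gg N^{0.937}$ respectively.
\end{Zam}

\begin{Zam}
One would like \eqref{loc} for all $\delta>1/2$ and without exceptional words
$u$. We prove neither, and we do not treat the density one form of the problem.
\end{Zam}

\section{Sources of the method}

The use of the circle method, together with the expression of a continuant as a
scalar product, is due to Bourgain and Kontorovich \cite{BK}. Separating words
by a congruence at one end and by direction at the other comes from
\cite[\S9]{K3}; we use this in Lemma \ref{nonconc} and on the major arcs. Lemma
\ref{mix} is a variant of Haagerup's inequality \cite{Ha}. The iteration in
Lemma \ref{inverse} resembles one in \cite{BFLM}.

The new ingredient is Theorem \ref{restr}. Its proof uses the two-ends
inequality of Wang and Wu \cite{WW1,WW2}, which rests on the Furstenberg set
estimate of Orponen--Shmerkin and Ren--Wang (see \cite{RW}). The plan of
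combining this inequality with orthogonality and induction on scales follows
\cite{WW1}.

\section{Notation}

Throughout, $1/2<\delta<1$. Implied constants may depend on $\A$ and on fixed
parameters, such as $\ep$, exponents and smooth weights. We write
$e(t)=e^{2\pi it}$ and $\T=\mathbb R/\Z$. The distance from a number or a vector
$\xi$ to the nearest integer point is $\|\xi\|$, and $\xi^\perp$ is $\xi$
rotated through a right angle. Lebesgue measure is denoted by $\mes$. The norm
$\|\cdot\|_p$ refers to Lebesgue measure on $\T^2$ and to counting measure on
finite sets, and $p'=p/(p-1)$. Sectors have their vertex at the origin.

\section{Continuants and matrices}

For $w=(a_1,\dots,a_k)$ put
\[
g_w=\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\cdots
\begin{pmatrix}0&1\\1&a_k\end{pmatrix},\qquad x_w=g_w\binom01 .
\]
Let $\bar w$ be the reversed word, and let $w_-$ be $w$ without its first
letter. We use the standard relations
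\begin{equation}\label{std}
g_w^t=g_{\bar w},\quad \ct{uv}=x_{\bar u}\cdot x_v,\quad
\ct u\ct v\le\ct{uv}\le2\ct u\ct v,\quad |[uv]-[u]|\le\ct u^{-2}.
\end{equation}
For nonempty $w$ we have $x_w=(\ct{w_-},\ct w)^t$ and
$\ct{w_-}\le\ct w\le(A+1)\ct{w_-}$. The vector $x_w$ is primitive and arises
from at most two words. Adding two letters at least doubles a continuant.

Let $V_\pm=\{x\in\mathbb R^2:\pm x_1x_2\ge0\}$.

\begin{Le}\label{cones}
{\rm(a)} We have $|g_wx|\asymp\ct w|x|$ for $x\in V_+$, and
$|g_w^{-1}x|\asymp\ct w|x|$ for $x\in V_-$.

{\rm(b)} Apart from the origin, a sector of opening $O(M^{-2})$ meets $O(1)$ of
the cones $g_wV_+$ with $\ct w\asymp M$. The same holds for the cones
$g_w^{-1}V_-$.
\end{Le}

\begin{proof}
The columns of $g_w$ are nonnegative and have length $\asymp\ct w$, and
$\det g_w=\pm1$. This gives the first part of (a). It also shows that the cone
$g_wV_+$, which contains $x_w$, has opening $\ll\ct w^{-2}$. Distinct primitive
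vectors of length $\ll M$ make an angle $\gg M^{-2}$, and the first part of (b)
follows. Rotation through a right angle interchanges $V_+$ and $V_-$ and
conjugates $g_w^{-1}$ to $\pm g_{\bar w}$. This gives the other two assertions.
\end{proof}

We shall also use the fact that, for a primitive vector $y$ and real $\theta$,
\begin{equation}\label{line}
\|\theta y\|<1/|y|\quad\Longrightarrow\quad\|\theta\|\le\|\theta y\|/|y|.
\end{equation}
Indeed, the integer point $n$ nearest to $\theta y$ has $|\det(n,y)|<1$, so it
is a multiple of $y$.

\section{Basic properties of the ensemble $\Omega(M)$}

For a fixed constant $C$ put
\[
\Omega(M)=\{w:M/C\le\ct w\le CM\},\qquad
\E_{w\in\Omega(M)}=M^{-2\delta}\sum_{w\in\Omega(M)}.
\]
By \eqref{count} this average has total mass $O(1)$. All our upper bounds hold
for every fixed $C$, and we enlarge $C$ without comment when words are cut or
joined. With this convention \eqref{std} gives, for $\Phi\ge0$ and
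$1\le m\le M$,
\begin{equation}\label{split}
\E_{w\in\Omega(M)}\Phi(w)\le
\E_{w_1\in\Omega(m)}\E_{w_2\in\Omega(M/m)}\Phi(w_1w_2).
\end{equation}
Conversely, a word has only $O(1)$ factorizations of this kind.

\begin{Le}\label{prod}
Fix $n$ and let $m=cM^{1/n}$, where $c>0$ is a small constant and $M$ is large.
Every $w\in\Omega(M)$ factors uniquely as $w_1\cdots w_nz$ with $w_i\in U(m)$.
Here $z$ is nonempty and $\ct z\ll1$.
\end{Le}

\begin{proof}
Remove the prefix lying in $U(m)$, and repeat. Each removal divides the
continuant by a number between $m$ and $2(A+1)m$.
\end{proof}

\begin{Le}\label{nonconc}
Let $S$ be a sector of opening $O(1/B)$, where $B\ge1$, and let
$\Lambda\subset\Z^2$ be a lattice of index $q$. Then
\[
\E_{w\in\Omega(M)}\1_{\{x_w\in S\cap\Lambda\}}\ll(Bq)^{-\delta}+M^{-2\delta}.
\]
\end{Le}

\begin{proof}
Distinct vectors $x_w\in\Lambda$ of length $\ll M$ make an angle $\gg q/M^2$. So
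if $Bq\ge M^2$, only $O(1)$ words occur. Otherwise write $w=w_1w_2w_3$ with
$w_1\in\Omega(\sqrt B)$ and $w_3\in\Omega(\sqrt q)$. Lemma \ref{cones}(b) leaves
$O(1)$ choices of $w_1$. There are $O((M^2/Bq)^\delta)$ choices of $w_2$.
Finally $x_{w_3}\in g_{w_1w_2}^{-1}\Lambda$, so the case already treated leaves
$O(1)$ choices of $w_3$.
\end{proof}

\begin{Le}\label{mix}
For measurable $Z\subset\T^2$ and $M\ge2$,
\[
\int_{\T^2}\Bigl(\sum_{w\in\Omega(M)}\1_Z(g_w^t\xi)\Bigr)^2d\xi
\ll M^{4\delta}(\mes Z)^2+M^{2\delta}(\log M)^2\mes Z.
\]
\end{Le}

\begin{proof}
The constant Fourier coefficient of $\1_Z$ gives the first term. By Parseval's
identity it remains to show that the matrix with entries
$|\{w\in\Omega(M):g_wx=x'\}|$, where $x,x'\in\Z^2\setminus\{0\}$, has norm
$\ll M^\delta\log M$.

Given $w$ and $x$, write $w=w_1w_2$, where $w_2$ is the shortest suffix with
$g_{w_2}x\in V_+$. If there is none, take $w_2=w$. Split the matrix into
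$O(\log M)$ parts according to the dyadic size $m$ of $\ct{w_2}$.

Either $w_2$ is empty or $x\in g_{(w_2)_-}^{-1}V_-$. So for given $x$ there are
$O(1)$ choices of $w_2$, by Lemma \ref{cones}(b), and $O((M/m)^{2\delta})$
choices of $w_1$. Likewise, either $w_1$ is empty or $x'\in g_{w_1}V_+$. So for
given $x'$ there are $O(1)$ choices of $w_1$ and $O(m^{2\delta})$ choices of
$w_2$. By Schur's test each part has norm $\ll M^\delta$.
\end{proof}

\section{A sufficient condition for the estimates \eqref{loc} and \eqref{pair}}

For a fixed nonnegative weight $\omega\in C_c^\infty((0,\infty)^2)$ put
\[
F_M(\xi)=M^{-2\delta}\sum_w\omega(x_w/M)e(x_w\cdot\xi),\qquad
F_M^*(\xi)=\sup_{v\in\mathbb R^2}\frac{|F_M(\xi+v)|}{(1+M|v|)^3}.
\]
The polynomial $F_M$ is reproduced by convolution with a Schwartz kernel at
scale $1/M$. Hence $F_M^*\ll|F_M|*M^2(1+M|\cdot|)^{-3}$, and
\begin{equation}\label{max}
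\|F_M^*\|_p\ll\|F_M\|_p\quad(p\ge1),\qquad\|F_M^*\|_2\ll M^{-\delta}.
\end{equation}

Let $N=LM$ with $L$ large, and let $n_u(d)$ be the number of words $v$ with
$\ct{uv}=d$. Fix $C_0\ge2$ so that $\gg N^{2\delta}$ words have continuant in
$(N/C_0,N]$. Define
\[
\mathcal E(N,M)=\sum_{u\in U(M)}\ \sum_{N/C_0<d\le N}n_u(d)^2,\qquad
\Sigma(\Theta)=N\,\E_{w\in\Omega(M)}\int_\Theta|F_L(\theta x_w)|^2d\theta
\quad(\Theta\subset\T).
\]
The words $v$ counted in $\mathcal E$ lie in $\Omega(L)$. Choose $\omega$ so
that $\omega(x_v/L)\ge1$ for all of them. Then \eqref{std} and Parseval's
identity give
\begin{equation}\label{parseval}
\mathcal E(N,M)\ll N^{2\delta-1}L^{2\delta}\,\Sigma(\T).
\end{equation}

\begin{Le}\label{suff}
Suppose that $\Sigma(\T)\ll1$ for $L=N^{1/(2\delta)}$ and all large $N$. Then
the conclusions of Theorems \ref{main} and \ref{pairs} hold.
\end{Le}

\begin{proof}
Put $M_0=N^{1-1/(2\delta)}$. By \eqref{parseval},
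$\mathcal E(N,M_0)\ll N^{2\delta}$. Let $\tau\ge M_0^{-2}$, and consider a pair
counted by $\Pi(N,\tau)$ with $d>N/C_0$. Its prefixes $u,u'\in U(M_0)$ satisfy
$|[u]-[u']|\le3\tau$. By Lemma \ref{nonconc}, each $u$ has
$O((\tau M_0^2)^\delta)$ such neighbours $u'$. Since
$2n_un_{u'}\le n_u^2+n_{u'}^2$, the number of these pairs is
\[
\ll(\tau M_0^2)^\delta\mathcal E(N,M_0)\ll\tau^\delta N^{4\delta-1}.
\]
For $\tau<M_0^{-2}$ it is $\ll N^{2\delta}$, by monotonicity. Summing over
$N,N/C_0,N/C_0^2,\dots$ gives the upper bound in \eqref{pair}.

For the lower bound, the diagonal contributes $\gg N^{2\delta}$. Also, $\R$ is
covered by $O(\tau^{-\delta})$ intervals of length $\tau$, by \eqref{count} and
\eqref{std}. Sorting the fractions by interval and by denominator, we get
$\Pi(N,\tau)\gg N^{4\delta}/(N\tau^{-\delta})$ from the Cauchy--Schwarz
inequality.

Now let $1\le M\le N/(2A+2)$. For $u\in U(M)$ we have
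$\sum_{d\le N}n_u(d)\gg(N/M)^{2\delta}$. By Cauchy--Schwarz and \eqref{pair},
\[
\sum_{u\in U(M)}\frac1{|\D_u(N)|}\ll\Bigl(\frac MN\Bigr)^{4\delta}\Pi(N,M^{-2})
\ll|U(M)|\Bigl(\Bigl(\frac MN\Bigr)^{2\delta}+\frac1N\Bigr).
\]
Markov's inequality gives \eqref{loc}.
\end{proof}

The next lemma transfers $\Sigma(\Theta)$ to the two-dimensional torus. Put
\[
R_{\Theta,\ell}(\xi)=N\,\E_{w\in\Omega(N/\ell)}
\mes\{\theta\in\Theta:\|\theta x_w-\xi\|\le1/\ell\}.
\]

\begin{Le}\label{torus}
Let $\ell=L$, or let $1\le\ell\le cL$ with $c>0$ a small constant. Then
\[
\Sigma(\Theta)\ll\ell^2\int_{\T^2}F_\ell^*(\xi)^2R_{\Theta,\ell}(\xi)\,d\xi.
\]
In the second case $F_\ell$ is formed with another fixed weight. This weight and
the constant in $\Omega(N/\ell)$ do not depend on $\ell$.
\end{Le}

\begin{proof}
The function $F_\ell^*$ changes by a bounded factor on discs of radius $1/\ell$.
It therefore suffices to prove
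\begin{equation}\label{cut}
\Sigma(\Theta)\ll N\,\E_{w\in\Omega(N/\ell)}\int_\Theta F_\ell^*(\theta x_w)^2d\theta.
\end{equation}
This is clear for $\ell=L$. Otherwise take a smooth nondecreasing function
$\phi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let the weight
$\omega_1$ agree with $\phi(x_2)-\phi(x_1)$ on the cone
$0<x_1\le x_2\le(A+1)x_1$. If $\ct v\ge2\ell$, the sum of $\omega_1(x_z/\ell)$
over the nonempty suffixes $z$ of $v$ telescopes to $1$. Therefore
\[
F_L(\xi)=L^{-2\delta}\sum_{w\in\Omega(L/\ell)}\sum_z
\omega(g_wx_z/L)\,\omega_1(x_z/\ell)\,e(x_z\cdot g_w^t\xi).
\]
By Fourier inversion the inner sum equals
$\ell^{2\delta}\int\widehat\omega(y)F_\ell(g_w^t\xi+g_w^ty/L)\,dy$. Since
$|g_w^ty|/L\ll|y|/\ell$, we obtain
$|F_L(\xi)|\ll\E_{w\in\Omega(L/\ell)}F_\ell^*(g_w^t\xi)$. Now take
$\xi=\theta x_u$, apply Cauchy--Schwarz, and use $g_w^tx_u=x_{\bar wu}$. This
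gives \eqref{cut}.
\end{proof}

\section{General estimates for trigonometric sums over the ensemble}

We begin with the geometric input. A line $x_1=a+bx_2$ with $|b|\le1$ is
identified with the point $(a,b)$. The other lines are treated by exchanging
the coordinates.

\begin{Th}[Wang and Wu {\cite[Theorem 1.5, $t=1$]{WW2}}]\label{ww}
Let $0<\ep_2<\ep_1<1$ and $0<\sigma<1$. Let $\mathcal L$ be a $\sigma$-separated
set of lines with $O(r/\sigma)$ members in every ball of radius $r\ge\sigma$.
For each $l\in\mathcal L$ let $Y(l)$ be a union of $\sigma$-discs lying in the
unit disc and in the $\sigma$-neighbourhood of $l$. Suppose that
$\mes Y(l)\ge\lambda\sigma$, and that every $\sigma\times\sigma^{\ep_1}$ piece
of this neighbourhood contains a proportion $O(\sigma^{\ep_2})$ of $Y(l)$. Then,
for every $\ep>0$,
\[
\mes\bigcup_lY(l)\gg\sigma^{\ep+\ep_1/2}\lambda^{1/2}\sum_l\mes Y(l).
\]
\end{Th}

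A \emph{tube} is the $1$-neighbourhood of a segment of length $\rho\ge2$.

\begin{Le}\label{inc}
Let $\cT$ be a finite family of tubes on a square torus of side at least
$10\rho$. Let $\Xi$ be a set with at most $J$ points in any unit disc. Suppose
that each $S\in\cT$ contains a set $Y_S\subset\Xi$ with $|Y_S|\ge a$, and that
any disc of radius $\rho^{1-\ep_1}$ contains at most $\rho^{-\ep_2}|Y_S|/J$
points of $Y_S$. Then
\[
|\Xi|\gg\rho^{-\ep_1}\Bigl(\frac a{J\rho}\Bigr)^{3/2}\mes\bigcup_{S\in\cT}S.
\]
\end{Le}

\begin{proof}
Take a boundedly overlapping cover by discs of radius $2\rho$ such that each
tube lies in one of them. It suffices to treat one disc and one of the two
classes of slopes. Identify each tube with its axis, after scaling the disc to
unit radius, and put $\sigma=1/(2\rho)$.

Let $\cT'$ be a maximal $\sigma$-separated subfamily with at most $10s$ members
in every ball of radius $s\sigma$, $s\ge1$. By maximality, every member of $\cT$
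lies in a ball of some radius $s\sigma$ containing $\gg s$ members of $\cT'$.
Select disjoint balls of this kind whose triples cover $\cT$. Their values of
$s$ sum to $O(|\cT'|)$, and the tubes in one tripled ball cover area
$O(s\rho)$. Thus $\mes\bigcup S\ll\rho|\cT'|$.

Shade $S\in\cT'$ by the unit discs centred at the projections of the points of
$Y_S$ on its axis. The shaded area is $\gg|Y_S|/J$, and the union of all the
shadings has area $\ll|\Xi|$. Apply Theorem \ref{ww} with
$\lambda\asymp a/(J\rho)$ and $\ep=\ep_1/2$.
\end{proof}

We say that a trigonometric polynomial $f$ on $\T^2$ has \emph{size} $M\ge1$ if
both coordinates of each of its frequencies are positive and $\asymp M$. We then
write $\|f\|_{(p)}=M^{2/p}\|f\|_p$.

Choose an integer $M'\asymp M$ and a function
$\omega_0\in C_c^\infty((0,1)^2)$, independent of $M$, with $\omega_0(x/M')=1$
at these frequencies. For a function $c$ on the grid
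$\Lambda=(M')^{-1}\Z^2/\Z^2$ put
\[
\cI c(\xi)=\sum_{\zeta\in\Lambda}c(\zeta)\kappa(\xi-\zeta),\qquad
\kappa(\xi)=(M')^{-2}\sum_x\omega_0(x/M')e(x\cdot\xi).
\]
Poisson summation gives $|\kappa(\xi)|\ll_D(1+M\|\xi\|)^{-D}$ for every $D$. The
polynomial $\cI c$ has size $M$, and the usual sampling relations hold for
$1\le p\le\infty$:
\begin{equation}\label{sample}
f=\cI(f|_\Lambda),\qquad\|\cI c\|_{(p)}\ll\|c\|_p,\qquad
\|f|_\Lambda\|_p\ll M^{2/p}\|f\|_p.
\end{equation}
The last of these holds for all polynomials of degree $O(M)$.

For $m\ge2$ define
\[
Tf(\xi)=m^{-2\delta}\sum_{w\in U(m)}f(g_w^t\xi).
\]
This operator is bounded on every $L^p$. If $f$ has size $M$, then $Tf$ has size
$mM$. The frequencies of the summands lie in the cones $g_wV_+$, so Lemma
\ref{cones}(b) gives
\begin{equation}\label{L2}
\|Tf\|_2\ll m^{-\delta}\|f\|_2.
\end{equation}

Fix a finite exponent $p\ge\min\{3,2/\delta\}$ and put
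$\nu=\max\{0,2-3\delta\}/p$. Then $p>2$ and $2/p-\delta\le\nu$.

\begin{Le}\label{key}
Fix $0<\ep<1/2$ and let $k=\lceil2/\ep^2\rceil$. Let $f_k$ have size
$M\le m^{O(1)}$. For $0\le i\le k$ put $f_i=T^{k-i}f_k$ and $M_i=m^{k-i}M$. Then
\[
\|f_0\|_{(p)}\ll\sum_{i=1}^km^{(\nu+2\ep)i}\|f_i\|_{(p)}+m^{3k}M_0^{2/p}\|f_0\|_2.
\]
\end{Le}

\begin{proof}
We may assume that $m$ is large and $f_0\ne0$. Let $\Lambda_i$, $\kappa_i$,
$\cI_i$ belong to the size $M_i$. Put $h=m^\eta$, with $\eta>0$ small enough in
terms of $\ep$ and $p$. The sign $\lesssim$ hides a factor $h^{O(1)}$, with
exponent independent of $\eta$.

\emph{Step 1: level sets.} By \eqref{sample} it suffices to estimate $f_0$ on
$\Lambda_0$. The points where $|f_0|\le m^{3k}\|f_0\|_2$ give the last term. The
other points fall into $O(\log m)$ sets $\Xi=\{\lambda<|f_0|\le2\lambda\}$. For
a nonempty set of this kind, \eqref{sample} with $p=2$ gives
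\begin{equation}\label{sparse}
1\le|\Xi|\ll M_0^2m^{-6k}.
\end{equation}
Put $\varphi=\1_\Xi\overline{f_0}/|f_0|$, and let $(\cdot,\cdot)$ denote the
bilinear pairing on a grid. Since $(\varphi,f_0)\ge\lambda|\Xi|$, it is enough
to prove
\begin{equation}\label{goal}
(\varphi,f_0)\lesssim|\Xi|^{1/p'}\sum_{i=1}^km^{(\nu+\ep)i}\|f_i\|_{(p)}.
\end{equation}

\emph{Step 2: a stopping rule.} For $w=w_1\cdots w_i$ with $w_j\in U(m)$ we
define a function $\varphi_w$ on $\Lambda_i$ and sets $Y(w,\zeta)\subset\Xi$,
$\zeta\in\Lambda_i$. Call the pair $(w,\zeta)$ \emph{heavy} if
\[
|Y(w,\zeta)|>m^{2/\ep+\ep i},
\]
and \emph{light} otherwise. For $i=0$ take $\varphi_w=\varphi$ and
$Y(w,\zeta)=\{\zeta\}\cap\Xi$. For $w=w'w_i$ put
\[
\varphi_w(\zeta)=\sum_{\zeta'}\varphi_{w'}(\zeta')\kappa_i(g_{w_i}^t\zeta'-\zeta),
\qquad Y(w,\zeta)=\bigcup_{\zeta'}Y(w',\zeta').
\]
Here $\zeta'\in\Lambda_{i-1}$ runs over the points for which $(w',\zeta')$ is
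light and $\|g_{w_i}^t\zeta'-\zeta\|\le h/M_i$. The part of the kernel removed
by the last condition has row and column sums $O_D(m^{-D})$ for every $D$. It is
negligible in all the estimates below.

Write $\rho=m^{2i}$ and $\gamma=\rho^\delta$. By induction on $i$,
\begin{equation}\label{ell}
\xi\in Y(w,\zeta)\quad\Longrightarrow\quad\|g_w^t\xi-\zeta\|\ll h/M_i.
\end{equation}
Thus $Y(w,\zeta)$ lies in an ellipse with axes $\asymp h/M_0$ and
$\asymp h\rho/M_0$. By \eqref{sparse} this ellipse is small compared with the
torus. It contains $O(h^2\rho)$ points of $\Lambda_0$, so heavy pairs occur only
for $i>1/\ep$. For fixed $w$, each $\xi$ starts $\lesssim1$ chains of grid
points in the recursion. Hence
\begin{equation}\label{l1}
|\varphi_w(\zeta)|\lesssim|Y(w,\zeta)|\lesssim\rho,\qquad
\sum_w\|\varphi_w\|_1\lesssim\gamma|\Xi|.
\end{equation}

For arbitrary functions $c_u$ on $\Lambda_i$, Lemma \ref{cones}(b) and
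\eqref{sample} give
\[
\sum_{\zeta'\in\Lambda_{i-1}}\Bigl|\sum_{u\in U(m)}\cI_ic_u(g_u^t\zeta')\Bigr|^2
\ll M_{i-1}^2\sum_u\|\cI_ic_u\|_2^2\ll m^2\sum_u\|c_u\|_2^2.
\]
By duality $\sum_{w_i}\|\varphi_{w'w_i}\|_2^2\ll m^2\|\varphi_{w'}\|_2^2$, and
therefore
\begin{equation}\label{l2}
\sum_w\|\varphi_w\|_2^2\ll\rho|\Xi|.
\end{equation}

Let $\Phi_i(\zeta)$ be $m^{-2\delta i}$ times the sum of $\varphi_w(\zeta)$ over
the heavy pairs of level $i$. Define $\Phi_*$ in the same way from the light
pairs of level $k$. Substitute $f_{i-1}=T\cI_i(f_i|_{\Lambda_i})$ at the light
pairs, successively for $i=1,\dots,k$. Up to a negligible error,
\begin{equation}\label{dec}
(\varphi,f_0)=\sum_{1/\ep<i\le k}(\Phi_i,f_i)+(\Phi_*,f_k).
\end{equation}
By \eqref{l1}, $\|\Phi_*\|_1\lesssim|\Xi|$ and
$\|\Phi_*\|_\infty\lesssim m^{2/\ep+\ep k}\le m^{2\ep k}$. Thus
$\|\Phi_*\|_{p'}\lesssim m^{\ep k}|\Xi|^{1/p'}$. By H\"older's inequality,
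\eqref{goal} will follow from
\begin{equation}\label{heavy}
\|\Phi_i\|_{p'}\lesssim m^{2/p+\nu i}|\Xi|^{1/p'},
\end{equation}
because $2/p<1<\ep i$.

\emph{Step 3: counting heavy pairs.} Fix $i>1/\ep$. By \eqref{l1}, the pairs
with $|\varphi_w(\zeta)|\le1$ contribute $\lesssim|\Xi|^{1/p'}$ to
$\|\Phi_i\|_{p'}$. Sort the other heavy pairs by the dyadic size $a$ of
$|\varphi_w(\zeta)|$. Then sort each class by the dyadic size $t$ of the number
of its pairs with the same $\zeta$. This gives $O(\log^2m)$ families. Let $\cT$
be one of them and $Z$ its set of points $\zeta$, so that $|\cT|\asymp t|Z|$.
We claim that
\begin{equation}\label{three}
|\cT|\lesssim\frac{\gamma|\Xi|}a,\qquad
|\cT|\ll\frac{\rho|\Xi|}{a^2},\qquad
\frac t\gamma|\cT|\lesssim\frac{m^2\rho^{1/2}|\Xi|}{a^{3/2}}.
\end{equation}
The first two bounds follow from \eqref{l1} and \eqref{l2}.

For the third, take a large constant multiple of $h/M_0$ as the unit of length.
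Each ellipse \eqref{ell} then lies in a tube $S$ of length $\rho$, on which
$\|g_w^t\xi-\zeta\|\ll h/M_i$ still holds. Apply Lemma \ref{mix} to
$\Omega(m^i)$ and the $O(h/M_i)$-neighbourhood of $Z$. Its measure in $\T^2$ is
$\lesssim|Z|/M_i^2$. By \eqref{sparse} and the first bound in \eqref{three},
\[
\gamma|Z|/M_i^2\lesssim\gamma^2\rho|\Xi|/M_0^2\ll1.
\]
In the new units we obtain $\int(\sum_S\1_S)^2\lesssim\gamma\rho|Z|$. By
Cauchy--Schwarz,
\begin{equation}\label{union}
\mes\bigcup S\gtrsim\frac{(\rho|\cT|)^2}{\gamma\rho|Z|}\asymp\frac{\rho t|\cT|}\gamma.
\end{equation}

Next we verify the non-concentration hypothesis of Lemma \ref{inc}. Let $v$ be
the difference of two points of $Y(w,\zeta)$ lying in a disc of radius
$\rho/m^2$. In the original units,
\[
|v|\ll hm^{2i-2}/M_0,\qquad|g_w^tv|\ll h/M_i.
\]
Put $v'=g_{w'}^tv$ and use Lemma \ref{cones}(a). If $v'\in V_-$, then
$|v|\asymp m^{i-1}|v'|$. If $v'\in V_+$, then $|g_w^tv|\asymp m|v'|$. In both
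cases $|v'|\ll h/M_{i-1}$. So, by \eqref{ell}, the points of $Y(w,\zeta)$ in the
disc come from $O(h^2)$ light pairs $(w',\zeta')$. Since $(w,\zeta)$ is heavy,
their number is $\ll h^2m^{-\ep}|Y(w,\zeta)|$.

Lemma \ref{inc} therefore applies with $\ep_1=1/i$, $\ep_2=\ep/(4i)$ and
$J\ll h^2$. As $|Y(w,\zeta)|\gtrsim a$, it gives
$|\Xi|\gtrsim m^{-2}(a/\rho)^{3/2}\mes\bigcup S$. Together with \eqref{union}
this proves \eqref{three}.

\emph{Step 4: conclusion.} Put $s=p'-1$ and $\alpha=\min\{s/2,1-s\}$. The part
$\Phi$ of $\Phi_i$ arising from $\cT$ is supported on $Z$, where
$|\Phi|\ll at/\gamma$. Raise the bounds \eqref{three} to the powers
$1-s-\alpha$, $\alpha$, $s$ and multiply them. Since $a\lesssim\rho$, we get
\[
\|\Phi\|_{p'}^{p'}\ll\frac{a^{1+s}}\gamma\Bigl(\frac t\gamma\Bigr)^s|\cT|
\lesssim m^{2s}a^{s/2-\alpha}\rho^{s/2+\alpha}\gamma^{-s-\alpha}|\Xi|
\lesssim m^{2s}\rho^{\,s-\delta(s+\alpha)}|\Xi|.
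\]
If $s\le2/3$, the power of $\rho$ equals $m^{(2-3\delta)si}\le m^{\nu p'i}$. If
$s>2/3$, then $p<3$, so $p\ge2/\delta$ and $s\le\delta$; the power of $\rho$ is
then $\rho^{s-\delta}\le1$. Since $s/p'=1/p$, this proves \eqref{heavy}.
\end{proof}

\begin{Th}\label{restr}
Fix $\ep>0$ and an integer $n\ge n_0(\ep)$. For every polynomial $f$ of size
$M\le m^{O(1)}$,
\[
\|T^nf\|_{(p)}\ll m^{(\nu+\ep)n}\|f\|_{(p)}.
\]
\end{Th}

\begin{proof}
Put $a_l=\|T^lf\|_{(p)}$ and take $k$ as in Lemma \ref{key}. For $l<k$ we have
trivially $a_l\ll m^ka_0$. For $k\le l\le n$, Lemma \ref{key}, \eqref{L2} and
the inequality $2/p-\delta\le\nu$ give
\[
a_l\ll\sum_{i=1}^km^{(\nu+2\ep)i}a_{l-i}+m^{3k+\nu l}a_0.
\]
By induction $a_n\ll m^{3k+(\nu+2\ep)n}a_0$. Take $n\ge3k/\ep$ and rename $\ep$.
\end{proof}

\begin{Sl}\label{Lp}
For $p=\min\{3,2/\delta\}$ we have $\|F_M^*\|_p\ll M^{-\delta+\ep}$.
\end{Sl}

\begin{proof}
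Use Lemma \ref{prod} with $n=n_0(\ep)$. Let $f(\xi)=\sum_ze(x_z\cdot\xi)$, the
sum being over the $O(1)$ possible remainders $z$; this polynomial has size $1$.
Up to a bounded factor, $F_M$ is obtained from $T^nf$ by the Fourier multiplier
$\omega(x/M)$. This multiplier is a convolution with a measure of bounded total
variation. Now apply Theorem \ref{restr}, where $\nu=2/p-\delta$, and
\eqref{max}.
\end{proof}

For $\delta\ge2/3$ the exponent $p=2/\delta$ cannot be increased. Indeed, for a
suitable weight $|F_M|\gg1$ on a disc of radius $\gg1/M$ about the origin.

\section{Study of the function $P(\xi)$}

For $K\ge1$ put
\[
P(\xi)=P_{M,K}(\xi)=\E_{w\in\Omega(M)}\1_{\{\|x_w\cdot\xi\|\le1/K\}}.
\]
Fix an even function $\upsilon\in C_c^\infty(\mathbb R)$ with
$\widehat\upsilon\ge\1_{[-1,1]}$. By Poisson summation,
\begin{equation}\label{psi}
\1_{\{\|t\|\le1/K\}}\le\psi(t):=K^{-1}\sum_k\upsilon(k/K)e(kt).
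\end{equation}

\begin{Le}\label{distr}
Let $\delta\ge2/3$, $K\le M^2$ and $r=2+1/\delta$. For every $\ep>0$ there is
$C_1$ such that, for large $M$ and $\lambda\ge C_1/K+M^{\ep-2\delta}$,
\[
\mes\{P>\lambda\}\ll M^\ep(KM)^{-2}\lambda^{-r}.
\]
\end{Le}

\begin{proof}
A smooth dyadic partition of the positive frequencies gives
\[
\psi=\frac{\upsilon(0)}K+2\operatorname{Re}\sum_{J=2^j\ll K}\frac JK\psi_J.
\]
Here $\psi_J$ has frequencies in $[J/2,2J]$, and
$|\psi_J(t)|\ll\Psi(t):=(1+J\|t\|)^{-2}$.

Let $\eta=\ep/20$, $s=n_0(\eta)$ and $n=\lceil1/\eta\rceil$. Apply Lemma
\ref{prod} with $sn$ factors, and put $\mu=m^s$, so that $\mu^n\asymp M$. For a
given $J$ and a given remainder $z$ define $H_0(\xi)=\psi_J(x_z\cdot\xi)$ and
$H_l=T^{sl}H_0$. Since $\psi\ge0$,
\begin{equation}\label{PH}
P\ll\frac1K+\sum_{z,J}\frac JK|H_n|.
\end{equation}

The polynomial $H_l$ has size $J\mu^l$. It satisfies
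$|H_l(\xi)|\ll\mu^{-2\delta l}\sum_y\Psi(y\cdot\xi)$, where $y$ runs over
$O(\mu^{2\delta l})$ distinct positive primitive vectors of length
$\asymp\mu^l$. Let $\lambda_l=C_2\mu^{-2\delta l}$ with $C_2$ large, and let
$E_l$ be the set of points of the corresponding grid where $|H_l|>\lambda_l$.
Then $E_0$ is empty. On $E_l$ we have $\sum_y\Psi(y\cdot\xi)\ge2$. As
$\Psi\le1$, it follows that
\[
\sum_{y\ne y'}\Psi(y\cdot\xi)\Psi(y'\cdot\xi)\ge1.
\]
Each summand changes by a bounded factor on a grid cell. Its integral is
$(\int\Psi)^2\ll J^{-2}$, because $y$ and $y'$ are linearly independent. Thus
\[
|E_l|\ll(J\mu^l)^2\mu^{4\delta l}J^{-2}\asymp\lambda_l^{-r}.
\]

Let $a_l=\|H_l\1_{E_l}\|_r$ and $G_l=\cI(H_l\1_{E_l})$. By \eqref{sample},
$\|G_l\|_{(r)}\ll a_l$ and $H_l=G_l+O(\lambda_l)$ everywhere. Hence
$H_{l+1}=T^sG_l+O(\lambda_l)$. Since $r\ge2/\delta$, Theorem \ref{restr} applies
with $p=r$ and $\nu=0$. It gives
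\[
a_{l+1}\ll\mu^\eta a_l+\lambda_l|E_{l+1}|^{1/r}\ll\mu^\eta a_l+\mu^2.
\]
So $a_n\ll\mu^{2+\eta n}\ll M^{3\eta}$. If $\lambda'$ exceeds a large multiple
of $M^{-2\delta}$, Chebyshev's inequality for $G_n$ yields
\[
\mes\{|H_n|>\lambda'\}\ll M^{3r\eta}(JM)^{-2}(\lambda')^{-r}.
\]
By \eqref{PH}, if $P>\lambda$ then $|H_n|\gg\lambda K/(J\log M)$ for some $z$
and $J$. Sum the resulting bounds, using $2<r<4$.
\end{proof}

\begin{Le}\label{inverse}
For every $n\ge1$ there is $D=D(n)$ with the following property. Let $m$ be
large, $M=m^n$, $K\ge m^3$ and $m^{-1/D}\le\lambda\le1$. If $P(\xi)\ge\lambda$,
then there is a positive integer $q\ll\lambda^{-D}$ with
$\|q\xi\|\ll\lambda^{-D}/(KM)$.
\end{Le}

\begin{proof}
Let $n=1$; we show that $D=4$ works. Let $X$ be the set of vectors $x_w$ counted
by $P(\xi)$. For $y\in X$ let $k(y)$ be the integer nearest to $y\cdot\xi$. By
Lemma \ref{nonconc}, some $y_1,y_2\in X$ make an angle $\gg\lambda^{1/\delta}$.
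Define a rational point $\xi_0$ by $y_i\cdot\xi_0=k(y_i)$, $i=1,2$. Then
$|\xi-\xi_0|\ll\lambda^{-1/\delta}/(Km)$.

Every $y\in X$ satisfies a relation $d_0y=d_1y_1+d_2y_2$ with integers
$d_i\ll m^2$ and $d_0\ne0$. The same relation holds for $k(y),k(y_1),k(y_2)$,
since the error is an integer of size $O(m^2/K)$. So $y\cdot\xi_0\in\Z$. Thus
$X$ lies in a lattice whose index is the denominator $q$ of $\xi_0$. Lemma
\ref{nonconc} gives $q\ll\lambda^{-1/\delta}$, as required.

For $n>1$ use \eqref{split} to write $w=w_1w_2$ with $w_2\in\Omega(m)$. The
words $w_1\in\Omega(m^{n-1})$ with $P_{m,K}(g_{w_1}^t\xi)\gg\lambda$ have mass
$\gg\lambda$. Apply the case $n=1$ to each of them. By the pigeonhole principle
a single $q\ll\lambda^{-4}$ satisfies $\|qg_{w_1}^t\xi\|\ll\lambda^{-4}/(Km)$
for words $w_1$ of mass $\gg\lambda^5$. The second coordinate of
$g_{w_1}^t\xi$ is $x_{w_1}\cdot\xi$. Hence
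\[
P_{m^{n-1},K'}(q\xi)\gg\lambda^5,\qquad K'\asymp\lambda^4Km.
\]
If $D(n)$ is large, then $K'\ge K$ and the induction hypothesis applies to
$q\xi$. It gives the result, since $K'm^{n-1}\asymp\lambda^4KM$.
\end{proof}

\begin{Le}\label{third}
If $K\asymp M^{2\delta}$, then $\|P\|_3\ll M^\ep/K$.
\end{Le}

\begin{proof}
Let $y_i=x_{w_i}$ with $w_i\in\Omega(M)$. By \eqref{psi}, $K^3\|P\|_3^3$ is at
most a constant times the average number of solutions of
$k_1y_1+k_2y_2+k_3y_3=0$ with $k_i\ll K$. The triples $y_1=y_2=y_3$ contribute
$\ll K^2M^{-4\delta}\ll1$.

For any other triple, let $d$ be the greatest common divisor of the numbers
$|\det(y_i,y_j)|$ and $\Delta$ the largest of them. Say
$\Delta=|\det(y_1,y_2)|$. There are $O(1+Kd/\Delta)$ solutions. Fix $y_1$, $y_2$
and $d\mid\Delta$. Then $y_3$ lies in a lattice of index $d$ and in a sector of
opening $O(\Delta/M^2)$. By Lemma \ref{nonconc} such $y_3$ have mass
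$\ll(\Delta/d)^\delta/K\le\Delta/(dK)$. It remains to sum over the $O(M^\ep)$
divisors $d$.
\end{proof}

\section{Proof of Theorems \ref{main}--\ref{small}}

Suppose that $L/M$ is large. By \eqref{line}, for $w\in\Omega(M)$ the set of
$\theta\in\T$ with $\|\theta x_w-\xi\|\le1/L$ has measure $O(1/N)$. It is empty
unless $\|x_w\cdot\xi^\perp\|\le|x_w|/L$. So, with a suitable $K\asymp L/M$,
\begin{equation}\label{RP}
R_{\Theta,L}(\xi)\ll P(\xi^\perp).
\end{equation}
Under the conditions of Lemma \ref{distr}, that lemma, H\"older's inequality and
Corollary \ref{Lp} give
\begin{equation}\label{level}
L^2\int_{\lambda<P(\xi^\perp)\le2\lambda}F_L^*(\xi)^2P(\xi^\perp)\,d\xi
\ll N^\ep\lambda L^{2-2\delta}(L^{-2}\lambda^{-r})^{1-\delta}
=N^\ep\lambda^{2\delta-1/\delta}.
\end{equation}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pairs}]
Let $\delta>1/\sqrt2$ and $L=N^{1/(2\delta)}$. By Lemma \ref{suff} it suffices
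to show that $\Sigma(\T)\ll1$. We have
\[
K\asymp L^{2-2\delta}=N^{1/\delta-1},\qquad
M^{2\delta}/K\asymp N^{2\delta-1/\delta},\qquad 2\delta-1/\delta>0.
\]
Let $\mathfrak M$ be the set of $\theta\in\T$ with $\|q\theta\|\le N^{-19/20}$
for some $1\le q\le N^{1/20}$, and let $\mathfrak m$ be its complement.

\textbf{Case 1: the minor arcs.} Fix $n$ with $M^{3/n}\le K$, and a small
$\sigma>0$. Suppose that $P(\xi^\perp)\ge N^{-\sigma}$ and
$\|\theta x_w-\xi\|\le1/L$. Lemma \ref{inverse} gives $q\ll N^{D\sigma}$ with
$\|q\theta x_w\|\ll N^{D\sigma}/L$. By \eqref{line},
$\|q\theta\|\ll N^{D\sigma-1}$, so $\theta\in\mathfrak M$. Thus
$P(\xi^\perp)<N^{-\sigma}$ wherever $R_{\mathfrak m,L}(\xi)\ne0$.

Apply Lemma \ref{torus} with $\ell=L$, together with \eqref{RP}. Where
$P\le2C_1/K$ use \eqref{max}, and on the higher dyadic levels use
\eqref{level}. For small $\ep$ we obtain
\[
\Sigma(\mathfrak m)\ll\frac{L^{2-2\delta}}K+N^{\ep-\sigma(2\delta-1/\delta)}\ll1.
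\]

\textbf{Case 2: the major arcs.} Cover $\mathfrak M$ by the sets
\[
\Theta=\{a/q+\beta:\ (a,q)=1,\ Q\le q<2Q,\ B\le1+N|\beta|<2B\},
\]
where $Q,B\ll N^{1/20}$ are powers of $2$. Apply Lemma \ref{torus} with
$\ell=C_3(QB)^2$, where $C_3$ is a large constant, and write
$R=R_{\Theta,\ell}$.

Let $w\in\Omega(N/\ell)$, $\theta=a/q+\beta\in\Theta$ and
$\|\theta x_w-\xi\|\le1/\ell$. Then $\xi$ is within $O(B/\ell)$ of the point
$ax_w/q$, whose denominator is exactly $q$. Distinct rational points with
denominators below $2Q$ are at least $1/(4Q^2)$ apart. Hence $\xi$ determines
$q$ and $ax_w\bmod q$, and it determines $\beta x_w$ up to $O(1/\ell)$. In
particular, for given $w$ and $\xi$ the possible $\theta$ have measure $O(1/N)$.

By \eqref{split}, write $w=w_1w_2w_3$ with $w_1\in\Omega(\sqrt B)$ and
$w_3\in\Omega(Q)$. Then $R\le\E_{w_1}\E_{w_2}R_g$, where $g=g_{w_1w_2}$ and
\[
R_g(\xi)=N\,\E_{w_3}\mes\{\theta\in\Theta:\|\theta gx_{w_3}-\xi\|\le1/\ell\}.
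\]
For large $B$ we have $|\beta x_w|\asymp B/\ell$, so $\xi$ confines $x_w$ to a
sector of opening $O(1/B)$. By Lemma \ref{cones}(b), only $O(1)$ words $w_1$
contribute at a given $\xi$. For bounded $B$ this is trivial. With
$j=1/(1-\delta)>2$, H\"older's inequality now gives
\begin{equation}\label{m1}
R^j\ll B^{-\delta(j-1)}\,\E_{w_1}\E_{w_2}R_g^j.
\end{equation}
Next, $\xi$ and $g$ confine $x_{w_3}$ to a lattice of index $q$. By Lemma
\ref{nonconc},
\begin{equation}\label{m2}
R_g\ll Q^{-\delta}.
\end{equation}

Finally, suppose that $(\theta,w_3)$ and $(\theta',w_3')$ contribute to
$R_g(\xi)$ at the same $\xi$. Then $q=q'$ and $q\mid\det(x_{w_3},x_{w_3'})$. This
leaves $O(Q^\ep)$ values of $q$ unless $x_{w_3}=x_{w_3'}$, and such pairs have
mass $O(Q^{-2\delta})$. For each $q$ the variables $\theta$, $\xi$, $\theta'$
range successively over sets of measure $O(QB/N)$, $O(\ell^{-2})$ and $O(1/N)$.
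Therefore
\begin{equation}\label{m3}
\ell^2\int R_g^2\ll QB(Q^\ep+Q^{1-2\delta})\ll Q^{1+\ep}B.
\end{equation}

By \eqref{m1}--\eqref{m3}, $\ell^2\int R^j\ll(QB)^{1+\ep-\delta(j-2)}$. Note
that $(1-\delta)(\delta(j-2)-1)=2\delta^2-1$. H\"older's inequality and
Corollary \ref{Lp} give
\[
\Sigma(\Theta)\ll\Bigl(\ell^2\int(F_\ell^*)^{2/\delta}\Bigr)^\delta
\Bigl(\ell^2\int R^j\Bigr)^{1-\delta}\ll(QB)^{1-2\delta^2+O(\ep)}.
\]
Since $2\delta^2>1$, the sum over $Q$ and $B$ is bounded. So
$\Sigma(\mathfrak M)\ll1$, and both theorems follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Take $M=N^{1/(2+2\delta)}$, so that $K\asymp M^{2\delta}$. We claim that
\[
\Sigma(\T)\ll L^2\int F_L^*(\xi)^2P(\xi^\perp)\,d\xi\ll N^\ep L^{2-2\delta}/K.
\]
The first inequality follows from Lemma \ref{torus} and \eqref{RP}. For
$\delta\le2/3$ the second follows from H\"older's inequality, Corollary \ref{Lp}
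and Lemma \ref{third}. For $2/3<\delta\le1/\sqrt2$, use \eqref{max} where
$P\ll M^\ep/K$ and \eqref{level} elsewhere. The exponent of $\lambda$ in
\eqref{level} is now nonpositive, so each of the $O(\log N)$ levels contributes
$\ll N^\ep K^{1/\delta-2\delta}\asymp N^\ep L^{2-2\delta}/K$.

Since $L^2/K\asymp N$, \eqref{parseval} gives
$\mathcal E(N,M)\ll N^{2\delta+\ep}$. By Cauchy--Schwarz and the choice of
$C_0$,
\[
N^{4\delta}\ll|U(M)|\,|\D(N)|\,\mathcal E(N,M).
\]
Hence $|\D(N)|\gg N^{-\ep}(N/M)^{2\delta}=N^{\delta(1+2\delta)/(1+\delta)-\ep}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, Stationary
measures and equidistribution for orbits of nonabelian semigroups on the torus,
J. Amer. Math. Soc. 24 (2011), 231--280.
\bibitem{BK} J. Bourgain, A. Kontorovich, On Zaremba's conjecture, Ann. of Math.
180 (2014), 137--196.
\bibitem{FK} D. A. Frolenkov, I. D. Kan, A strengthening of a theorem of
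Bourgain--Kontorovich II, Moscow J. Combin. Number Theory 4 (2014).
\bibitem{Ha} U. Haagerup, An example of a non nuclear $C^*$-algebra, which has
the metric approximation property, Invent. Math. 50 (1979), 279--293.
\bibitem{He1} D. Hensley, The distribution of badly approximable numbers and
continuants with bounded digits, in: Th\'eorie des nombres (Quebec, 1987), de
Gruyter, 1989, 371--385.
\bibitem{He2} D. Hensley, A polynomial time algorithm for the Hausdorff
dimension of continued fraction Cantor sets, J. Number Theory 58 (1996), 9--45.
\bibitem{Hu} S. Huang, An improvement to Zaremba's conjecture, Geom. Funct.
Anal. 25 (2015), 860--914.
\bibitem{J} O. Jenkinson, On the density of Hausdorff dimensions of bounded type
continued fraction sets: the Texan conjecture, Stoch. Dyn. 4 (2004), 63--76.
\bibitem{K3} I. D. Kan, A strengthening of a theorem of Bourgain--Kontorovich
III, arXiv:1407.4054.
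\bibitem{K5} I. D. Kan, A strengthening of a theorem of Bourgain and Kontorovich
V, Trudy Mat. Inst. Steklova 296 (2017), 133--139.
\bibitem{K21} I. D. Kan, A strengthening of the Bourgain--Kontorovich method:
three new theorems, Sb. Math. 212 (2021), 921--964.
\bibitem{K22} I. D. Kan, Strengthening of the Bourgain--Kontorovich theorem on
small values of Hausdorff dimension, Funktsional. Anal. i Prilozhen. 56:1
(2022), 66--80.
\bibitem{RW} K. Ren, H. Wang, Furstenberg sets estimate in the plane,
arXiv:2308.08819.
\bibitem{Sh} I. D. Shkredov, On some results of Korobov and Larcher and
Zaremba's conjecture, arXiv:2603.14116.
\bibitem{WW1} H. Wang, S. Wu, Restriction estimates using decoupling theorems
and two-ends Furstenberg inequalities, arXiv:2411.08871.
\bibitem{WW2} H. Wang, S. Wu, Two-ends Furstenberg estimates in the plane,
arXiv:2509.21869.
\bibitem{Za} S. K. Zaremba, La m\'ethode des ``bons treillis'' pour le calcul
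des int\'egrales multiples, in: Applications of Number Theory to Numerical
Analysis, Academic Press, 1972, 39--119.
\bibitem{Zh} X. Zhang, Expansion in $\mathrm{SL}_2(\Z/q\Z)$ and Zaremba's
conjecture, arXiv:2605.02518.
\end{thebibliography}
\end{document}
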